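\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bd}{\partial\Omega}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Commutators on arbitrary convex domains]{Commutators of the Szeg\H o projection and Nehari's theorem on arbitrary convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the bounded and the compact commutators of the Szeg\H o projection $S$ on every bounded convex domain $\Omega\subset\C^n$, with no assumption of smoothness, curvature or finite type. The commutator $[b,S]$ is bounded on $L^2(\bd)$ if and only if $b$ has bounded mean oscillation on the shadows of Kobayashi balls, and it is compact if and only if this oscillation also vanishes at the boundary. The resulting $VMO$ space contains all continuous functions exactly when $\bd$ contains no complex disc. We also prove Nehari's theorem and the weak factorization $H^1=H^2\odot H^2$, with respect to surface measure, on every such domain.
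\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded convex domain containing $0$, and let $\sigma$ be surface measure on $\bd$. Write $\|\cdot\|_p$ for the norm of $L^p(\sigma)$ and $H^p$ for the closure of the holomorphic polynomials in $L^p(\sigma)$. The Szeg\H o projection $S$ is the orthogonal projection of $L^2(\sigma)$ onto $H^2$.

For the unit ball, Coifman, Rochberg and Weiss \cite{CRW} described the bounded commutators of $S$ by $BMO$, and proved weak factorization and Nehari's theorem. Uchiyama \cite{U} described compact commutators on $\R^d$ by $VMO$, and Lacey and Li \cite{LL} extended his theorem to two weights. In several complex variables, Krantz and Li \cite{KL1,KL2} treated smooth strictly pseudoconvex domains. The commutator theorem was carried to strongly pseudoconvex $C^2$ domains by Duong, Lacey, Li, Wick and Wu \cite{DLLWW} for Cauchy type integrals, and by Duong, Lanzani, Li and Wick \cite{DLLW} for $S$. On smooth convex domains of finite type, $S$ is a singular integral \cite{MS} and weak factorization holds \cite{BPS,GP}. For the Bergman space, Zimmer \cite{Z} characterized bounded and compact Hankel operators on all convex domains.

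All of these Hardy space results use a smooth boundary with a curvature or type condition. We show that convexity alone is enough. The shadow $Q_z\subset\bd$ of a point $z\in\Omega$ is the radial projection of the unit ball about $z$ in a metric comparable to Kobayashi's. We define $BMO(\bd)$ and $VMO(\bd)$ by the $L^2$ mean oscillation on shadows; see Section~\ref{s:pre}.

\begin{theorem}\label{t:main}
Suppose $\Omega\subset\C^n$ is a bounded convex domain and $b\in L^2(\sigma)$. Then $[b,S]$ is bounded on $L^2(\sigma)$ if and only if $b\in BMO(\bd)$, with $\|[b,S]\|\approx\|b\|_{BMO}$. It is compact if and only if $b\in VMO(\bd)$.
\end{theorem}

The usual tools are missing here. We have no estimate for the Szeg\H o kernel. Shadows need not shrink to points, and the John--Nirenberg inequality can fail: on the bidisc, every $L^2$ function of $z_2$ supported in $|z_2|\le1/2$ lies in $BMO(\bd)$. As in the two weight setting of \cite{LL}, smooth functions need not lie in $VMO$, so compactness cannot be proved by smoothing the symbol. We state the two directions separately.

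\begin{theorem}\label{t:suff}
If $b\in BMO(\bd)$, then $\|[b,S]\|\lesssim\|b\|_{BMO}$. If $b\in VMO(\bd)$, then $[b,S]$ is compact.
\end{theorem}

To approximate $bf$ by a holomorphic function $g$, we solve a $\bar\partial$ equation inside $\Omega$ for the radial derivative of $g$. A weighted square function inequality on complex lines carries the estimate to the boundary.

\begin{theorem}\label{t:nece}
Suppose $b\in L^2(\sigma)$. If $[b,S]$ is bounded, then $\|b\|_{BMO}\lesssim\|[b,S]\|$. If $[b,S]$ is compact, then $b\in VMO(\bd)$.
\end{theorem}

Here a local form of M.~Riesz's theorem replaces non-degeneracy of the kernel. Applied to the symbols $e^{isb}$, it controls the median oscillation of $b$, which we then upgrade to the $L^2$ oscillation.

\begin{remark}
Theorem~\ref{t:main} concerns $L^2(\sigma)$. We make no claim about other exponents or about Bloom's two weight setting.
\end{remark}

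The space $VMO(\bd)$ detects complex structure in the boundary. The next result is a Hardy space counterpart of the theorem of Fu and Straube \cite{FS} on the $\bar\partial$-Neumann operator.

\begin{theorem}\label{t:vmo}
The commutator $[b,S]$ is compact for every $b\in C(\bd)$ if and only if $\bd$ contains no affine complex disc.
\end{theorem}

Limani, Perfekt and Rydhe \cite{LPR} have announced that Nehari's theorem fails for the Hardy space of the distinguished boundary of the bidisc. For surface measure it holds on every convex domain, the bidisc included.

\begin{theorem}\label{t:nehari}
Suppose $\Omega\subset\C^n$ is a bounded convex domain. Every $F\in H^1$ can be written as
\[
F=\sum_j f_jg_j,\qquad f_j,g_j\in H^2,\qquad \sum_j\|f_j\|_2\|g_j\|_2\lesssim\|F\|_1 .
\]
If a linear functional $\Gamma$ on polynomials satisfies $|\Gamma(fg)|\le\|f\|_2\|g\|_2$, then $\Gamma(F)=\int F\phi\,d\sigma$ for some $\phi$ with $\|\phi\|_\infty\lesssim1$.
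\end{theorem}

Section~\ref{s:pre} contains the definitions and the estimates on complex lines. Theorems~\ref{t:suff} and~\ref{t:nece} are proved in Section~\ref{s:proof}, Theorem~\ref{t:vmo} in Section~\ref{s:vmo}, and Theorem~\ref{t:nehari} in Section~\ref{s:nehari}.

Unless a subscript says otherwise, the constants $c$, $C$ and those in $\lesssim$ depend only on $n$ and on radii $r_0,R_0$ with $\{|z|<r_0\}\subset\Omega\subset\{|z|<R_0\}$. We write $|E|$ for volume and $\av f_E$ for the average of $f$ on $E$.

\section{Preliminaries}\label{s:pre}

\begin{definition}
For $z\in\Omega$, let $\|\cdot\|_z$ be the norm with unit ball
\[
I_z=\{v\in\C^n:\ z+\lambda v\in\Omega\text{ for all }\lambda\in\C,\ |\lambda|\le1\}.
\]
Let $d$ be the path distance defined by these norms, with open balls $B(z,\rho)$. The \emph{shadow} of $B(z,\rho)$ is
\[
Q(z,\rho)=\{\zeta\in\bd:\ r\zeta\in B(z,\rho)\text{ for some }0\le r<1\},\qquad Q_z=Q(z,1).
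\]
\end{definition}

It is well known that $d$ is comparable to the Kobayashi distance. We will not need this.

\begin{definition}
Put $\osc(b;Q)=\av{|b-\av b_Q|^2}_Q^{1/2}$. A function $b\in L^2(\sigma)$ is in $BMO(\bd)$ if $\|b\|_{BMO}=\sup_{z}\osc(b;Q_z)$ is finite. It is in $VMO(\bd)$ if in addition $\osc(b;Q_z)\to0$ as $z\to\bd$.
\end{definition}

For $b\in L^2(\sigma)$, the commutator is defined by the form $\int bSu\,\bar v\,d\sigma-\int bu\,\overline{Sv}\,d\sigma$ with $u,v\in L^\infty$. For bounded $f\in H^2$ we have $[b,S]f=H_bf:=bf-S(bf)$.

\subsection{Shadows}
Put $\delta(r\zeta)=1-r$ for $\zeta\in\bd$. This function is concave, Lipschitz, and comparable to the distance to $\bd$. Put $V_z=(\Omega-z)\cap(z-\Omega)\supset I_z$. The sets $I_z$ and $V_z$ depend concavely on $z$. Hence, for $w\in\Omega$ with $w-z\in s\overline{V_z}$,
\begin{equation}\label{e:conc}
(1-s)_+I_z\subset I_w\subset(1+s)I_z .
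\end{equation}
The same holds for $V_z$, and for non-negative concave functions such as $\delta$. Write $[w]_z=1+\|w-z\|_z$. From \eqref{e:conc} we get in turn
\[
[u]_z\le[w]_z[u]_w,\quad [w]_z\le e^{d(z,w)},\quad z+\tfrac12I_z\subset B(z,1),\quad |B(z,\rho)|\approx_\rho|I_z| .
\]
Also $\|v\|_z\lesssim|v|/\delta(z)$, and the two sides are comparable when $v$ and $z$ lie on one complex line through $0$. So such a line meets $B(z,\rho)$ in a set of diameter $\lesssim_\rho\delta(z)$. For $\zeta\in\bd$, $0\le s\le r<1$ and $0\le t\le1$,
\begin{equation}\label{e:ray}
[r\zeta]_{s\zeta}\lesssim1,\qquad d(r\zeta,s\zeta)\lesssim\log\frac{1-s}{1-r},\qquad d(tz,tw)\le d(z,w).
\end{equation}
The last inequality holds because $t\Omega\subset\Omega$. In particular, each $\zeta\in Q(z,\rho)$ satisfies $d((1-\delta(z))\zeta,z)\lesssim_\rho1$ and $[\zeta]_z\lesssim_\rho1$.

\begin{lemma}\label{l:shadow}
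\begin{enumerate}
\item $\sigma(Q(z,\rho))\approx_\rho|I_z|/\delta(z)$.
\item For each $\rho$ there is $\rho'\ge\rho$ with this property. If $Q(w,\rho)$ meets $Q(z,\rho)$ and $\delta(w)\le2\delta(z)$, then $Q(w,\rho)\subset Q(z,\rho')$ and $[w]_z\lesssim_\rho1$.
\item Every $Z\subset\Omega$ contains points $z_i$ with disjoint shadows $Q_{z_i}$, such that each $w\in Z$ has $Q_w\cap Q_{z_i}\ne\emptyset$ and $\delta(w)\le2\delta(z_i)$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A ray that meets $B(z,\rho)$ does so in length $\lesssim_\rho\delta(z)$, and it meets $B(z,\rho+1)$ in length $\gtrsim_\rho\delta(z)$. Polar coordinates give (1).

In (2), one ray contains points $z'\in B(z,\rho)$ and $w'\in B(w,\rho)$, and $\delta(w')\lesssim_\rho\delta(z')$. Either $z'=tw'$ with $t\le1$, or $d(z',w')\lesssim_\rho1$ and we put $t=1$. In both cases \eqref{e:ray} gives $tB(w,\rho)\subset B(z,\rho')$ and $[w]_z\le[tw]_z[w]_{tw}\lesssim_\rho1$.

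For (3), run through the layers $2^{-j-1}<\delta\le2^{-j}$ in order. In each, add a maximal family of shadows disjoint from one another and from those already chosen.
\end{proof}

For $\Lambda\ge1$ put $z_\Lambda=tz$, where $t=(1-\Lambda\delta(z))_+$. Then $d(z,z_\Lambda)\lesssim\log2\Lambda$, so $\sigma(Q_{z_\Lambda})\lesssim\Lambda^C\sigma(Q_z)$. If $w\in\Omega$, $\zeta\in\bd$ and $|\zeta-w|\le\Lambda\delta(z)$, then $d(t\zeta,tw)\lesssim1$, since $\delta\ge1-t$ on $t\overline\Omega$. We may therefore fix $\rho_1\ge2$ such that
\begin{equation}\label{e:arc}
w\in B(z,1),\quad|\zeta-w|\le\Lambda\delta(z)\quad\Longrightarrow\quad\zeta\in Q(z_\Lambda,\rho_1).
\end{equation}
We take $\rho_1$ at least as large as the radius $\rho'$ that corresponds to $\rho=1$, and we put $\rho_0=\rho_1'$.

\subsection{Peak functions}
The norm $\|v\|_z$ is the supremum of $|\xi(v)|$ over complex linear functionals $\xi$ with $\re\xi\le1$ on $\Omega-z$. Taking a net, choose a set $\Xi_z$ of at most $C$ of them with $\max_{\xi\in\Xi_z}|\xi(v)|\ge\frac12\|v\|_z$. Define $k_0=1$ and
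\[
k_z(u)=\prod_{\xi\in\Xi_z}\big(2-\xi(u-z)\big)^{-n-2},\qquad z\neq0.
\]
This is holomorphic near $\overline\Omega$, hence a uniform limit of polynomials. For a constant $L$ we have on $\overline\Omega$
\begin{equation}\label{e:peak}
[u]_z^{-L}\lesssim|k_z(u)|\lesssim[u]_z^{-n-2},\qquad|\nabla k_z|\lesssim|k_z|/\delta(z).
\end{equation}
Surface area is monotone on convex sets, and $I_z$ has inradius $\approx\delta(z)$. So $\sigma\{[\zeta]_z\le R\}\lesssim R^{2n-1}\sigma(Q_z)$. Moreover $\sigma(Q_z)\lesssim\delta(z)$, because $|I_z|\lesssim\delta(z)^2$. Thus the functions $\hat k_z=\sigma(Q_z)^{-1/2}k_z$ are bounded in $H^2$ and tend weakly to $0$ as $z\to\bd$.

From a maximal $c$-separated set $\{w_j\}$ for $d$, we obtain smooth functions $0\le\chi_j\le1$ supported in $w_j+\frac12I_{w_j}$. Their supports have bounded overlap, the sets $\{\chi_j=1\}$ cover $\Omega$, and $|d\chi_j(v)|\lesssim\|v\|_{w_j}$.

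\begin{lemma}\label{l:dbar}
Suppose $\alpha$ is a $\bar\partial$-closed $(0,1)$-form on $\Omega$ with $|\alpha_z(v)|\le a(z)\|v\|_z$ and $\int a^2\delta<\infty$. Then $\bar\partial E=\alpha$ has a solution with $\int_\Omega|E|^2\delta\lesssim\int_\Omega a^2\delta$.
\end{lemma}

\begin{proof}
We argue as in \cite{Z}. The Donnelly--Fefferman estimate, in the form of \cite{Bl}, says the following. If $\phi,\psi$ are plurisubharmonic on a pseudoconvex domain and $i\partial\psi\wedge\bar\partial\psi\le i\partial\bar\partial\psi$, then there is a solution with $\int|E|^2e^{-\phi}\le4\int|\alpha|^2_{i\partial\bar\partial\psi}e^{-\phi}$.

Let $\mathcal K=\sum|e_j|^2$ be the Bergman kernel on the diagonal. The mean value property and the test function $k_z$ give $\mathcal K(z)\approx|I_z|^{-1}$. Cauchy's estimate for the vector $(e_j)$ on $z+\frac12I_z$ gives $|\partial\log\mathcal K(v)|\lesssim\|v\|_z$. Testing the extremal formula for the Bergman metric with $\xi(\cdot-z)k_z$, $\xi\in\Xi_z$, shows that the Levi form of $\log\mathcal K$ is $\gtrsim\|v\|_z^2$. Take $\psi=c\log\mathcal K$ and the convex function $\phi=-\log\delta$.
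\end{proof}

\subsection{Estimates on complex lines}
A \emph{slice} is the intersection $D$ of $\Omega$ with a complex line through $0$. The measure $\sigma$ is comparable to the average over slices of arc length $ds$ on $\partial D$. Volume is a constant times the average of $|w|^{2n-2}dA(w)$. For $0\ne w\in D$ put
\[
Pv(w)=\int_{\partial D}v(\zeta)\,\frac{\delta(w)}{|\zeta-w|^2}\,ds(\zeta).
\]
Since $D$ is convex, the harmonic extension of $v\ge0$ to $D$ is $\lesssim Pv$. This standard bound follows by comparison with supporting half-planes at $\zeta$ and at the boundary point nearest to $w$. We have $P1\lesssim1$, and the part $|\zeta-w|>\Lambda\delta(w)$ contributes $\lesssim1/\Lambda$. The kernel is $\lesssim1/\delta(w)$, and a slice meets $B(z,\rho)$ in area $\lesssim_\rho\delta(z)^2$. Hence
\begin{equation}\label{e:Pav}
\av{Pv}_{B(z,\rho)}\lesssim_\rho\frac1{\sigma(Q_z)}\int v\,d\sigma,\qquad v\ge0 .
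\end{equation}

Put $JF=F+\sum z_j\partial_jF$, so that $J^{-1}G(z)=\int_0^1G(tz)\,dt$. Put $F^*(\zeta)=\sup_{r<1}|F(r\zeta)|$. Part (3) below is a variant of the inequality of Chang, Wilson and Wolff \cite{CWW}.

\begin{lemma}\label{l:hardy}
Let $F$ be holomorphic near $\overline\Omega$.
\begin{enumerate}
\item For $p=1,2$ we have $\|F^*\|_p^p+\int_\Omega|JF|^2|F|^{p-2}\delta\lesssim\|F\|_p^p$.
\item If $v\ge0$ and $\av v_{Q_z}\le1$ for all $z$ near $\bd$, then $\int|F|^2v\,d\sigma\lesssim\|F\|_2^2$.
\item There is $\gamma>0$ such that for $0\le v\le1$,
\[
\int|F|^2v\,d\sigma\lesssim\int_\Omega|JF(z)|^2\,\av{Pv}_{B(z,1)}^\gamma\,\delta(z)\,dz .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On each slice $|F|^{p/2}\lesssim P(|F|^{p/2})$, so the maximal theorem on $L^2(\partial D)$ bounds $F^*$. The function $u=(|F|^2+\epsilon)^{p/2}$ satisfies $\Delta u\gtrsim|\nabla F|^2(|F|^2+\epsilon)^{p/2-1}$. Integrate by parts twice on lines parallel to the real coordinate axes. Since $\delta$ is concave, Lipschitz and zero on $\bd$, we get $\int_\Omega\delta\Delta u\lesssim\int u\,d\sigma$. Let $\epsilon\to0$.

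(2) By the sub-mean value property, Fubini's theorem and Lemma~\ref{l:shadow}(1), for $r$ near $1$,
\[
\int|F(r\zeta)|^2v\,d\sigma\lesssim\int_{\delta(w)\approx1-r}\frac{|F(w)|^2}{|I_w|}\int_{Q_w}v\,d\sigma\,dw\lesssim\|F^*\|_2^2 .
\]

(3) Let $\mathcal P$ be the Poisson integral on the unit disc $\mathbb D$. For $r>1$ and a non-zero $\omega\ge0$ in $L^r$, the function $W=\mathcal P(\omega^r)^{1/r}$ satisfies $\Delta W=(1-r)|\nabla W|^2/W$. Hence, for holomorphic $\Phi$,
\[
\Delta(|\Phi|^2W)\le4|\Phi'|^2W+4|\Phi\Phi'||\nabla W|-(r-1)|\Phi|^2\frac{|\nabla W|^2}W\le\frac{4r}{r-1}|\Phi'|^2W .
\]
If $\Phi$ is continuous on $\overline{\mathbb D}$ and $\Phi(0)=0$, Green's formula and Fatou's lemma give
\begin{equation}\label{e:green}
\int_{\partial\mathbb D}|\Phi|^2\omega\lesssim_r\int_{\mathbb D}|\Phi'(u)|^2\,\mathcal P(\omega^r)^{1/r}\log\frac1{|u|}\,dA(u).
\end{equation}

Regard a slice $D$ as a subset of $\C$, with coordinate $w$. Let $\varphi:\mathbb D\to D$ be conformal with $\varphi(0)=0$, and put $h=u\varphi'/\varphi$. Then $|h|\approx|\varphi'|$. On the boundary, $\arg h$ is the angle between the radius and the outer normal, so $|\arg h|\le\pi/2-c$. Thus $|h|^q\approx\re h^q$ for some fixed $q>1$, which gives $\mathcal P(|\varphi'|^q)\lesssim|\varphi'|^q$.

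Take $1<r<q$, $\gamma=1/r-1/q$ and $\omega=(v\circ\varphi)|\varphi'|$. By H\"older's inequality, $\mathcal P(\omega^r)^{1/r}\lesssim|\varphi'|\,\mathcal P(v\circ\varphi)^\gamma$. Apply \eqref{e:green} to $\Phi=(wF)\circ\varphi$, and note that $(wF)'=JF$. By Koebe's theorem,
\[
\int_{\partial D}|F|^2v\,ds\lesssim\int_D|JF|^2(Pv)^\gamma\,\delta\,\log\frac{eR_0}{|w|}\,dA .
\]
Averaging over slices produces the factor $\omega_0=|w|^{2-2n}\log(eR_0/|w|)$. Now use $|JF(w)|^2\lesssim\av{|JF|^2}_{B(w,1)}$ and Fubini's theorem. If $r$ is close to $q$, then $\omega_0^{1/(1-\gamma)}$ has bounded averages on the balls $B(z,1)$. H\"older's inequality gives (3).
\end{proof}

By (3) with $v=1$ and approximation by dilates, $J^{-1}$ maps the holomorphic functions in $L^2(\Omega,\delta)$ boundedly into $H^2$. Inequality (3) persists for these functions.

\begin{lemma}\label{l:riesz}
Let $F$ be holomorphic near the closure of a slice $D$, let $0\ne w\in D$ and $A\ge1$. Then
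\[
|\im F(w)|^2+\frac1{\delta(w)}\int_{\partial D\cap\{|\zeta-w|\le A\delta(w)\}}|F-F(w)|^2ds\lesssim_A P(|\im F|^2)(w).
\]
\end{lemma}

\begin{proof}
Put $X=P(|\im F|^2)$ and $\delta=\delta(w)$. Then $|\im F|^2\lesssim X$ on $D$. For $A\le a\le2A$, let $D_a=D\cap\{|u-w|<a\delta\}$, and put $\Phi=F-F(w)$. On $\partial D_a$ we have $d\zeta/(i(\zeta-w))=e^{i\alpha}ds/|\zeta-w|$, with $\cos\alpha\gtrsim_A1$ by convexity. Taking the real part of $\int_{\partial D_a}\Phi^2d\zeta/(i(\zeta-w))=0$ gives
\[
\int_{\partial D_a}|\Phi|^2ds\lesssim_A\int_{\partial D_a}|\im\Phi|^2ds .
\]
Average in $a$. The right side is then $\lesssim_A\delta X(w)+\delta^{-1}\int_{D_{2A}}X\,dA$. Finally, $\delta(u)\lesssim|\zeta-u|$ implies
\[
\int_{D_{2A}}\frac{\delta(u)}{|\zeta-u|^2}\,dA(u)\lesssim_A\frac{\delta^3}{|\zeta-w|^2},\qquad\zeta\in\partial D,
\]
so $\int_{D_{2A}}X\,dA\lesssim_A\delta^2X(w)$.
\end{proof}

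\section{Proof of the main result: Theorem \ref{t:main}}\label{s:proof}

We prove Theorems~\ref{t:suff} and~\ref{t:nece}, which together give Theorem~\ref{t:main}. Since $[\bar b,S]=-[b,S]^*$, we may assume that $b$ is real.

Let $\eta>0$ be a small constant, fixed in the course of the next lemma. Let $m_b(z)$ be the infimum of those $\lambda$ for which, for some $c\in\R$, we have $|b-c|\le\lambda$ outside a fraction $\eta$ of $Q(z,\rho_0)$. To treat boundedness and compactness together, we use the hypothesis
\begin{equation}\label{e:H}
\sup_\Omega m_b<M,\qquad\limsup_{z\to\bd}m_b(z)<1,
\end{equation}
where $M\ge1$. Implied constants do not depend on $M$. We write $\theta$ for any function on $\Omega$ with
\[
\sup_\Omega\theta\le C_M,\qquad\limsup_{z\to\bd}\theta(z)\le C .
\]
The following substitute for the John--Nirenberg inequality uses the median argument of John and Str\"omberg \cite{St}.

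\begin{lemma}\label{l:JN}
Assume \eqref{e:H}. There are $\delta_0>0$, a smooth real function $\beta$ on $\Omega$ and a real function $b_1$ on $\bd$ with the following properties. Here $\kappa(z)=1$ if $\delta(z)<\delta_0$, and $\kappa(z)=M$ otherwise.
\begin{enumerate}
\item $|d\beta_z(v)|\lesssim\kappa(z)\|v\|_z$.
\item $\av{\exp(|b_1-\beta(z)|/\kappa(z))}_{Q(z,\rho_1)}\lesssim1$.
\item The set $U=\{|b-b_1|>C\}$ satisfies $\int_U|g|^2d\sigma\le\frac12\|g\|_2^2$ for $g\in H^2$.
\item If $\osc(b;Q(z,\rho_0))\le1$ for $z$ near $\bd$, then $\|(b-b_1)f\|_2\lesssim\|f\|_2$ for polynomials $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta_0$ so that $m_b<1$ on $\{\delta<C_1\delta_0\}$, with $C_1$ large. Choose $c(z)$ as in the definition of $m_b(z)$, with $\lambda=1$ on this set and $\lambda=M$ elsewhere. Put $\beta=\sum c(w_j)\chi_j/\sum\chi_j$. The estimates below for $\delta(z)<\delta_0$ involve only points with $\delta<C_1\delta_0$. For the other $z$ we divide $b$ by $M$. So we may argue as if $\kappa=1$.

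If $d(z,w)\le1$, then $Q(z,\rho_0)$ and $Q(w,\rho_0)$ both contain $Q_z$. For small $\eta$ this forces $|c(z)-c(w)|\le2$. We obtain (1), and
\begin{equation}\label{e:med}
|b-\beta(z)|\le3\quad\text{outside a fraction $\eta$ of }Q(z,\rho_0).
\end{equation}
Let $b_1(\zeta)$ be the point nearest to $b(\zeta)$ in the interval between the lower and upper limits of $\beta(r\zeta)$ as $r\to1$.

(2) Fix $\epsilon>0$. For $\delta(z)\ge\epsilon$ put
\[
N_z(\zeta)=\sup_{\epsilon\le1-r\le\delta(z)}|\beta(r\zeta)-\beta(z)|,\qquad X=\sup_z\av{e^{N_z}}_{Q(z,\rho_1)}<\infty .
\]
For $\zeta\in Q(z,\rho_1)$, the quantity $|\beta(r\zeta)-\beta(z)|$ is at most a constant $C_0$ when $1-r=\delta(z)$. Put $\lambda=C_0+7$. If $N_z(\zeta)>\lambda$, let $w(\zeta)$ be the first later point of the ray at which this quantity equals $\lambda$. Select points $z_i$ among the $w(\zeta)$ by Lemma~\ref{l:shadow}(3).

Each such $\zeta$ lies in some $Q(z_i,\rho_1)$ with $\delta(w(\zeta))\le2\delta(z_i)$. Then $N_z(\zeta)\le\lambda+C+N_{z_i}(\zeta)$, by (1) and \eqref{e:ray}. The sets $Q_{z_i}$ are disjoint and lie in $Q(z,\rho_0)$. On at least half of $Q_{z_i}$ we have $|b-\beta(z_i)|\le3$, hence $|b-\beta(z)|>3$. By \eqref{e:med}, $\sum\sigma(Q_{z_i})\le2\eta\,\sigma(Q(z,\rho_0))$. Therefore
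\[
X\le e^\lambda+C\eta\,e^{\lambda+C}X,
\]
with constants independent of $\eta$. For small $\eta$ we get $X\le2e^\lambda$. Let $\epsilon\to0$. This shows that $b_1$ is finite almost everywhere and proves (2).

(3) and (4). Let $z$ be near $\bd$ and $1-r<\delta(z)$. Apply Lemma~\ref{l:shadow}(3) to $\{r\zeta:\zeta\in Q_z\}$. This covers $Q_z$ by shadows $Q(z_i,\rho_1)$ of total measure $\lesssim\sigma(Q_z)$, on which $|\beta(r\zeta)-\beta(z_i)|\lesssim1$. By \eqref{e:med}, $|b-\beta(r\,\cdot)|\le C$ outside a fraction $C\eta$ of $Q_z$. Under the hypothesis of (4), we also get $\av{|b-\beta(r\,\cdot)|^2}_{Q_z}\lesssim1$. Since $|b-b_1|\le\liminf_{r\to1}|b-\beta(r\,\cdot)|$, Fatou's lemma gives both bounds for $b-b_1$. Now apply Lemma~\ref{l:hardy}(2), with $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:suff}]
By chaining overlapping balls,
\[
\eta^{1/2}m_b(z)\le\osc(b;Q(z,\rho_0))\lesssim\sup_{d(w,z)\le\rho_0}\osc(b;Q_w).
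\]
So $cb/\|b\|_{BMO}$ satisfies \eqref{e:H} with $M=1$, together with the hypothesis of Lemma~\ref{l:JN}(4). If $b\in VMO(\bd)$, every multiple of $b$ satisfies both hypotheses for some $M$. Under these hypotheses we show that
\begin{equation}\label{e:goal}
\|H_bf\|_2\le C_M\|f\|_2,\qquad\limsup_j\|H_bf_j\|_2\le C
\end{equation}
for polynomials $f$, and for polynomials $f_j$ of norm one that tend weakly to $0$.

Let $E$ be the solution of $\bar\partial E=-Jf\,\bar\partial\beta$ of least norm in $L^2(\Omega,\delta)$. It is linear in $f$, and Lemma~\ref{l:dbar} gives
\begin{equation}\label{e:E}
\int_\Omega|E|^2\delta\lesssim\int_\Omega|Jf|^2\kappa^2\delta .
\end{equation}
The function $G=\beta Jf+E$ is holomorphic. It lies in $L^2(\Omega,\delta)$, since $\beta$ grows at most like $\log(1/\delta)$. Put $g=J^{-1}G\in H^2$. Then
\[
\|H_bf\|_2\le\|(b-b_1)f\|_2+\|b_1f-g\|_2 ,
\]
and Lemma~\ref{l:JN}(4) bounds the first term.

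For $t\in\R$, let $v_t$ be the indicator of $\{|b_1-t|\le1\}$. By Jensen's inequality, $|g-b_1f|^2\le\int_\R|g-tf|^2v_t\,dt$. Also $J(g-tf)=E+(\beta-t)Jf$. Lemma~\ref{l:hardy}(3) therefore gives
\begin{equation}\label{e:main}
\|b_1f-g\|_2^2\lesssim\int_\Omega\big(|E|^2+|Jf|^2\big)\theta\,\delta,
\end{equation}
where
\[
\theta(z)=\int_\R\big(1+|t-\beta(z)|^2\big)\av{Pv_t}^\gamma_{B(z,1)}\,dt .
\]

We check that $\theta$ has the two required bounds. Put $T=|t-\beta(z)|$ and split $Pv_t(w)$ at $|\zeta-w|=\Lambda\delta(z)$. Note that $|\beta(z)-\beta(z_\Lambda)|\lesssim\kappa(z_\Lambda)\log2\Lambda$. By \eqref{e:arc}, \eqref{e:Pav} and Lemma~\ref{l:JN}(2),
\[
\av{Pv_t}_{B(z,1)}\lesssim\Lambda^{-1}+\Lambda^C\av{v_t}_{Q(z_\Lambda,\rho_1)}\lesssim\Lambda^{-1}+\Lambda^{C}e^{-T/\kappa(z_\Lambda)} .
\]
The choice $\Lambda=e^{cT/M}$ bounds this by $Ce^{-cT/M}$ for all $z$. For fixed $T$, the choice $\Lambda=e^{cT}$ bounds it by $Ce^{-cT}$ once $z$ is close to $\bd$. Dominated convergence gives the bounds for $\theta$.

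The first inequality of \eqref{e:goal} now follows from \eqref{e:E}, \eqref{e:main} and Lemma~\ref{l:hardy}(1). For the second, $Jf_j$ and $E_j$ tend weakly to $0$ in $L^2(\Omega,\delta)$. Since $Jf_j$ and $G_j$ are holomorphic, both $Jf_j$ and $E_j$ tend to $0$ locally uniformly. So only the values of $\kappa$ and $\theta$ near $\bd$ matter in \eqref{e:E} and \eqref{e:main}, and \eqref{e:goal} is proved.

By scaling, $\|H_b\|\lesssim\|b\|_{BMO}$, and $H_b$ is compact when $b\in VMO(\bd)$. For bounded real $b$ we have $[b,S]=H_bS-(H_bS)^*$. Truncating $b$ does not increase its oscillation, so this identity extends to real $b\in BMO(\bd)$ by passing to weak limits. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nece}]
\emph{Step 1: bounded symbols.} We claim that for real $a$ with $|a|\le1$, and all $z\in\Omega$ and $\Lambda\ge1$,
\begin{equation}\label{e:bdd}
\osc(a;Q(z,\rho_0))^2\lesssim\Lambda^C\|H_a\hat k_{z_\Lambda}\|_2^2+\Lambda^{-1}.
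\end{equation}
Put $k=k_{z_\Lambda}$. Let $g$ be a polynomial, $e=g-ak$ and $h=g/k$. For $w\in B(z,\rho_0+2)$ we have $[w]_{z_\Lambda}\lesssim1$, so $|k(w)|\approx1$. Either $k=1$ or $\delta(z_\Lambda)\ge\Lambda\delta(z)$. So by \eqref{e:peak}, the function $F=g/k(w)$ satisfies
\[
|F(\zeta)-a(\zeta)|\lesssim|e(\zeta)|+\min\Big(1,\frac{|\zeta-w|}{\Lambda\delta(z)}\Big).
\]
Thus $P(|F-a|^2)(w)\lesssim P(|e|^2)(w)+\Lambda^{-1}$. Now $|\im F|\le|F-a|$ and $F(w)=h(w)$. Lemma~\ref{l:riesz}, on the slice $D$ through $w$, gives
\begin{equation}\label{e:loc}
|\im h(w)|^2+\frac1{\delta(w)}\int_{\partial D\cap\{|\zeta-w|\le A\delta(w)\}}|a-h(w)|^2ds\lesssim P(|e|^2)(w)+\Lambda^{-1}.
\end{equation}
By \eqref{e:Pav}, the right side has average $\lesssim\epsilon:=\|e\|_2^2/\sigma(Q_z)+\Lambda^{-1}$ on $B(z,\rho_0+2)$.

Interior estimates for the pluriharmonic function $\im h$ on $w+\frac12I_w$ give $|dh_w(v)|^2\lesssim\epsilon\|v\|_w^2$ for $w\in B(z,\rho_0+1)$. So $|h-h(z)|^2\lesssim\epsilon$ on that ball. Take the constant $A$ large. Then each $\zeta\in Q(z,\rho_0)$ lies in the arc of \eqref{e:loc} for all $w$ in a disc of radius $c\delta(z)$ in $\C\zeta\cap B(z,\rho_0+1)$. Averaging \eqref{e:loc} over $B(z,\rho_0+1)$, we get $\av{|a-h(z)|^2}_{Q(z,\rho_0)}\lesssim\epsilon$. The infimum over $g$ gives \eqref{e:bdd}.

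\emph{Step 2: medians.} Differentiating the form on $L^\infty$ gives
\[
e^{isb}Se^{-isb}-S=i\int_0^se^{itb}[b,S]e^{-itb}\,dt .
\]
So $\|[e^{isb},S]\|\le|s|\,\|[b,S]\|$, and $[e^{isb},S]$ is compact if $[b,S]$ is. The number $\osc(e^{isb};Q)^2$ is the average of $1-\cos s(b(\zeta)-b(\zeta'))$ over $Q\times Q$. Since $1-x^{-1}\sin x\ge\frac12$ for $|x|\ge2$,
\[
\frac1{s_0}\int_0^{s_0}\osc(e^{isb};Q(z,\rho_0))^2ds\le\frac\eta2\quad\Longrightarrow\quad m_b(z)\le\frac2{s_0}.
\]
Apply \eqref{e:bdd} to $\cos sb$ and $\sin sb$. Taking $\Lambda$ large and then $s_0\|[b,S]\|$ small, we get $m_b\lesssim\|[b,S]\|$. If $[b,S]$ is compact, let $z\to\bd$ and then $\Lambda\to\infty$ in \eqref{e:bdd}. This gives $\osc(e^{isb};Q(z,\rho_0))\to0$ for each $s$. By dominated convergence, $m_b(z)\to0$.

\emph{Step 3: means.} By Step 2 and scaling, it remains to show that \eqref{e:H} implies
\begin{equation}\label{e:up}
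\osc(b;Q_z)^2\lesssim\|H_b\hat k_z\|_2^2+\theta(z).
\end{equation}
Indeed, we take $M=1$ for boundedness, and we apply \eqref{e:up} to all multiples of $b$ for compactness.

Write $(b-\beta(z))\hat k_z=g+H_b\hat k_z$ with $g\in H^2$. By Lemma~\ref{l:JN}(3), $\|g\|_2^2\le2\int_{\bd\setminus U}|g|^2d\sigma$. Since $|k_z|\approx1$ on $Q_z$,
\[
\osc(b;Q_z)^2\lesssim\|(b-\beta(z))\hat k_z\|_2^2\lesssim\|H_b\hat k_z\|_2^2+1+\|(b_1-\beta(z))\hat k_z\|_2^2 .
\]
For $v\ge0$, Fubini's theorem gives $\int v\,d\sigma\lesssim\delta(z)^{-1}\int_{\delta(w)\approx\delta(z)}\av v_{Q_w}dw$. For such $w$ and $\zeta\in Q_w$, comparison with the point $(1-\delta(w))\zeta$ gives $[w]_z\lesssim[\zeta]_z$. By Lemma~\ref{l:JN}(2),
\begin{equation}\label{e:last}
\|(b_1-\beta(z))\hat k_z\|_2^2\lesssim\frac1{|I_z|}\int_\Omega\frac{\kappa(w)^2+|\beta(w)-\beta(z)|^2}{[w]_z^{2n+4}}\,dw .
\end{equation}
Introduce the relative depth
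\begin{equation}\label{e:t}
t(z,w)=\sup\{t:\ tI_z\subset I_w\}=\sup\{t:\ w+tI_z\subset\Omega\}.
\end{equation}
It is concave in $w$, and $t(z,z)=1$. Integrating Lemma~\ref{l:JN}(1) along the segment from $z$ to $w$ gives
\[
\kappa(w)+|\beta(w)-\beta(z)|\lesssim M[w]_z\log\big(2+1/t(z,w)\big).
\]
The factor $M$ can be dropped when $[w]_z<\delta_0/\delta(z)$. Shrinking the convex set $\Omega\cap(z+RI_z)$ toward $z$ by the factor $1-\tau$ shows that its part where $t(z,w)<\tau$ has volume $\lesssim\tau R^{2n}|I_z|$. Summing over dyadic $R$ and $\tau$, we see that \eqref{e:last} is $\lesssim1+M^2\min(1,\delta(z)/\delta_0)^2$. This proves \eqref{e:up}.
\end{proof}

\section{Continuous functions and $VMO(\bd)$: proof of Theorem \ref{t:vmo}}\label{s:vmo}

By Theorem~\ref{t:main}, we must decide when $C(\bd)\subset VMO(\bd)$.

\subsection{Boundaries without discs}
Suppose $z_j\to\zeta\in\bd$ and $v_j\in I_{z_j}$, with $v_j\to v\ne0$. Then $\zeta+\mathbb Dv\subset\overline\Omega$. The center of this disc lies in $\bd$, so by convexity the whole disc does. Thus, if $\bd$ contains no disc, the diameter of $I_z$ tends to $0$ as $z\to\bd$. So does the diameter of $Q_z\subset z+CI_z$, and every continuous function lies in $VMO(\bd)$.

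\subsection{Boundaries with a disc}
Suppose $\zeta+\overline{\mathbb D}v\subset\bd$ with $v\ne0$, and put $z=r\zeta$. Then $rv\in I_z$. Put $z_\pm=z\pm rv/4$. For $\epsilon\le1/2$, the shadows $Q(z_\pm,\epsilon)$ lie in $Q_z$ and have measure $\gtrsim_\epsilon\sigma(Q_z)$. They lie within Euclidean distance $C(\epsilon+\delta(z))$ of $z_\pm$. Fix $\epsilon$ small compared with $|v|$ and let $r\to1$. The oscillation on $Q_z$ of the linear function $u\mapsto\sum u_j\bar v_j$ stays bounded below. So this function is not in $VMO(\bd)$. \qed

\section{Hankel forms: weak factorization and Nehari's theorem}\label{s:nehari}

Theorem~\ref{t:nehari} requires a reproducing kernel that has rapid decay and is bounded on $L^2(\Omega)$. The first lemma supplies the decay, and the next two supply the boundedness.

\begin{lemma}\label{l:kernel}
For each integer $N>2n$ there is a continuous kernel $K(u,w)$ on $\Omega\times\Omega$, holomorphic in $u$, such that $|K(u,w)|\lesssim_N|I_w|^{-1}[u]_w^{-N}$ and $F(u)=\int_\Omega K(u,w)F(w)\,dw$ for all polynomials $F$.
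\end{lemma}

\begin{proof}
We use the formula of Berndtsson and Andersson \cite{BA} in the form of \cite{A}. Fix $u$. Let $\nabla$ be contraction with $2\pi i\sum(w_l-u_l)\partial/\partial w_l$, minus $\bar\partial_w$. A \emph{weight} is a smooth form $g=g_{0,0}+\dots+g_{n,n}$ with $\nabla g=0$ and $g_{0,0}(u)=1$. Products of weights are weights. If $q$ is a $(1,0)$-form and the scalar part of $1+\nabla q$ has no zeros, then $(1+\nabla q)^{-N}$ is a weight. For a smooth domain $\Omega'\Subset\Omega$ containing $u$,
\[
F(u)=\int_{\Omega'}Fg_{n,n}+\int_{\partial\Omega'}F\,\mathcal B\wedge g,
\]
where $\mathcal B$ is the full Bochner--Martinelli form, which is bounded away from $u$.

We take the locally finite product
\[
g=\prod_j\prod_{\xi\in\Xi_{w_j}}\Big(1+\nabla\frac{\chi_j\,d\xi}{4\pi i}\Big)^{-N}.
\]
The scalar parts $1-\frac12\chi_j(w)\xi(u-w)$ have real part at least $\frac14$. At each $w$, one of them has modulus $\gtrsim[u]_w$, and only boundedly many factors differ from $1$. The forms $\bar\partial\chi_j$ and $d\xi$ in those factors are bounded with respect to $\|\cdot\|_w$. So $g_{n,n}=K(u,w)\,dw$ satisfies the stated bound.

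Since $[u]_w\ge\delta(u)/\delta(w)$, all Euclidean coefficients of $g$ are $O(\delta(w)^{N-2n})$ for fixed $u$. Hence the boundary term tends to $0$ as convex domains $\Omega'$ exhaust $\Omega$.
\end{proof}

The first step of the next proof shows that the Hilbert matrix of a convex set is bounded. For this operator and its boundedness see Bampouras and Perfekt \cite{BP} and Bampouras \cite{Ba}. We include an argument, and we then add a gain near the boundary.

\begin{lemma}\label{l:real}
Let $D\subset\R^k$ be open, bounded and convex, and put $W_y=(D-y)\cap(y-D)$. For $R\ge1$ and $0<\tau\le1$, the kernel
\[
|W_y|^{-1}\,\mathbf 1\{x\in y+RW_y,\ \ x+\tau W_y\not\subset D\}
\]
defines an operator on $L^2(D)$ of norm at most $CR^k\tau^c$, where $C,c>0$ depend only on $k$.
\end{lemma}

\begin{proof}
Let $h$ be the support function of $D$, and put $\mathcal Lf(\xi)=\int_De^{\xi\cdot x-h(\xi)}f(x)\,dx$. Extend $e^{-s}$ from $s\ge0$ to a Schwartz function $\varphi$ on $\R$ with $k$ vanishing moments. Then
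\[
\mathcal Lf(\xi)=\frac1{2\pi}\int_\R\hat\varphi(t)e^{ith(\xi)}\hat f(t\xi)\,dt,\qquad\int_\R|\hat\varphi(t)||t|^{-k/2}dt<\infty .
\]
By Plancherel's theorem, $\mathcal L:L^2(D)\to L^2(\R^k)$ has norm at most $C$.

The kernel of $\mathcal L^*\mathcal L$ is a constant times the volume of the polar body $(D-m)^\circ$, where $m=(x+y)/2$. This volume is $\gtrsim|W_m^\circ|\gtrsim|W_m|^{-1}$, by the Rogers--Shephard inequality and John's theorem. Let $\mathcal M_R$ have kernel $|W_y|^{-1}\mathbf 1\{x\in y+RW_y\}$. On its support $W_m\subset(1+R)W_y$, so $\|\mathcal M_R\|\le CR^k$.

Now fix $(y,x)$ in the support of the given kernel. The function $t(p)=\sup\{t:p+tW_y\subset D\}$ is concave, with $t(m)\ge\frac12$ and $t(x)\le\tau$. Let $l=\lfloor\log_4(1/\tau)\rfloor$. Choose $p_1,\dots,p_l$ in order on the segment from $m$ to $x$, with $t(p_j)=4^{-j}$. On $U_j=p_j+\frac12W_{p_j}$ we have $\frac12\le4^jt\le\frac32$, so these sets are disjoint.

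Since $x-p_j\in\overline{W_{p_j}}$, the real form of \eqref{e:conc} shows that every $u\in U_j$ satisfies
\[
\{x\}\cup\bigcup_{i>j}U_i\subset u+6W_u,\qquad|W_u|\le3^k|U_j|,\qquad u\in y+3RW_y .
\]
Sum over the increasing chains of $s$ sets $U_j$. The kernel of $\mathcal M_{3R}\mathcal M_6^s$ at $(y,x)$ is then at least $\binom ls3^{-ks}|W_y|^{-1}$. For a small $\epsilon=\epsilon(k)$, the operator $\mathcal M_{3R}\sum_{s\ge0}(\epsilon\mathcal M_6)^s$ has norm at most $CR^k$. Its kernel at $(y,x)$ is at least $(1+3^{-k}\epsilon)^l|W_y|^{-1}$, which proves the lemma.
\end{proof}

\begin{lemma}\label{l:tent}
For $R\ge2$, the kernel $|I_z|^{-1}\mathbf 1\{\|w-z\|_z<R\}$ defines an operator on $L^2(\Omega)$ of norm at most $CR^C$. Consequently, the kernel $|I_w|^{-1}[u]_w^{-N}$ is bounded on $L^2(\Omega)$ for large $N$.
\end{lemma}

\begin{proof}
The difficulty is that $V_z$ can be much longer than $I_z$ in some real directions. We find a scale at which each direction is either short or almost flat, and we apply Lemma~\ref{l:real} transversally to the flat ones. We may assume that $R$ is large.

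\emph{Step 1: types.} Put $\ell_0=R$, $\ell_{i+1}=\ell_i^{K_2}$ and $\tau_i=\ell_i^{-K_1}$ for $0\le i\le2n$. The constants $K_1\ll K_2$ are chosen below. For $p\in\Omega$, diagonalize the John ellipsoids of $V_p$ and $I_p$ simultaneously. For some $i\le2n$, none of the $2n$ ratios of axes lies in $(\ell_i,\ell_{i+1}]$. Call the least such $i$ the \emph{type} of $p$.

Let $\Omega_i$ be the union of the sets $p+\frac12I_p$ with $p$ of type $i$. For $z\in\Omega_i$, the long axes span a real subspace $Y_z$ with
\begin{equation}\label{e:type}
V_z\subset C\ell_iI_z+Y_z,\qquad Y_z\cap\ell_{i+1}I_z\subset CV_z .
\end{equation}
It is a proper subspace, since $2I_z\not\subset V_z$. With $t$ as in \eqref{e:t}, define operators by the kernels
\begin{align*}
T_i&:\quad|I_z|^{-1}\mathbf 1\{z\in\Omega_i,\ \|w-z\|_z<6R,\ \tau_i/3\le t(z,w)\le3\tau_i\},\\
T_*&:\quad|I_z|^{-1}\mathbf 1\{\|w-z\|_z<6R,\ t(z,w)\ge\tau_{2n}/3\}.
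\end{align*}
By Schur's test, $\|T_*\|\le CR^C$.

\emph{Step 2: chains.} Let $\|w-z\|_z<R$ and $p_0=z$. Suppose $p_j$ has type $i$. If $t(p_j,w)\ge\tau_i$, stop. Otherwise choose $p_{j+1}$ on the segment from $p_j$ to $w$ with $t(p_j,p_{j+1})=\tau_i$. By concavity, $\|w-p_j\|_{p_j}<R$ for all $j$, and $|p_{j+1}-w|\le\tau_i|p_j-w|$. So the process stops after some number $s$ of steps.

Let the intermediate points vary in $p_j+\frac12I_{p_j}$ and use \eqref{e:conc}. With $T=\sum T_i$, the kernel of $T^sT_*$ at $(z,w)$ is at least $9^{-ns}|I_z|^{-1}$. So the operator in the lemma is dominated by $\sum_s(9^nT)^sT_*$. It suffices to prove that $\|T_i\|\lesssim1/R$.

\emph{Step 3: localization.} Fix $i$ and put $\lambda=CR/\tau_i$. Let $\mathbb B$ be the unit ball of $\R^{2n}$. Write the John ellipsoid of $I_z$ as $a_z\mathbb B$, with $a_z$ upper triangular with positive diagonal. Put $g_z=\left(\begin{smallmatrix}a_z&z\\0&1\end{smallmatrix}\right)$. On the support of the kernel of $T_i$ we have $g_w=g_zh$, with $h$ upper triangular and $\|h^{\pm1}\|\le\lambda$.

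Every upper triangular matrix with positive diagonal factors uniquely as $\Delta\nu ua$. Here $\Delta$ is diagonal with entries in $\lambda^{\mathbb Z}$, and $a$ is diagonal with entries in $[1,\lambda)$. The matrices $\nu$ and $u$ are unipotent, with $(j,l)$ entries in $\lambda^{3(l-j)}\mathbb Z$ and in $[0,\lambda^{3(l-j)})$ respectively, for $j<l$. Partition $\Omega_i$ into pieces according to the pair $(\Delta,\nu)$ of $g_z$.

We have $ah=u'a'$, where $a'$ is diagonal with entries in $[\lambda^{-1},\lambda^2]$, and $u'$ is unipotent with entries of modulus at most $\lambda^3$. Thus $g_w=\Delta\nu uu'a'$. Given $w$, there are boundedly many choices of $\Delta$. Given also $\Delta$, there are boundedly many choices of $\nu$. To see this, apply the automorphism that divides the $(j,l)$ entry by $\lambda^{3(l-j)}$. It makes $\nu$ an integer matrix and puts $uu'$ in a fixed compact set.

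So each $w$ interacts with boundedly many pieces, and it suffices to estimate $T_i$ with $z$ restricted to one piece. Choose $z_0$ in the piece, and use real affine coordinates in which $g_{z_0}$ is the identity. All points $p=z,w$ that occur then satisfy
\[
|p|\le\Lambda,\qquad\Lambda^{-1}\mathbb B\subset I_p\subset\Lambda\mathbb B,\qquad\Lambda=\ell_i^{CK_1}.
\]
We choose $K_2$ so that $\ell_{i+1}\ge\Lambda^{10}$.

\emph{Step 4: the local estimate.} Let $Y=Y_{z_0}$, let $\pi$ be the orthogonal projection onto $Y^\perp$, and put $D=\Omega\cap Y^\perp$. By \eqref{e:conc} and \eqref{e:type}, the points $p=z,w$ satisfy
\begin{equation}\label{e:flat}
Y\cap\Lambda^7\mathbb B\subset V_p,\qquad\pi V_p\subset\Lambda^3\mathbb B .
\end{equation}
In particular $p-\pi p\in\frac12V_p$. So $\pi p\in D$, and the sets $I$ and $V$ change by a factor at most $2$ from $p$ to $\pi p$. Put $y=\pi z$, $x=\pi w$ and $W_y=V_y\cap Y^\perp$. We claim that
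\begin{equation}\label{e:W}
\tfrac14\pi I_z\subset W_y\subset C\ell_i\,\pi I_z .
\end{equation}
The first inclusion follows from $\pi I_z\subset I_z+(Y\cap\Lambda\mathbb B)\subset2V_z$. For the second, let $v\in V_z\cap Y^\perp$, so that $|v|\le\Lambda^3$. By \eqref{e:type}, $v=v_1+v_2$ with $v_1\in C\ell_iI_z$ and $v_2\in Y_z$. Then $\|v_2\|_z\le2\Lambda^4$, so $v_2\in C\Lambda^{-6}V_z$. By \eqref{e:flat}, $|\pi v_2|<\Lambda^{-1}$. Hence $v=\pi v_1+\pi v_2\in C\ell_i\pi I_z$, which proves \eqref{e:W}.

It follows that $x\in y+24RW_y$. Moreover $x+100\tau_iW_y\not\subset D$. Otherwise $50\tau_iW_y\subset V_w$. Since $I_z\subset4W_y+(Y\cap\Lambda\mathbb B)$, we would get $4\tau_iI_z\subset V_w$, contrary to $t(z,w)\le3\tau_i$.

For fixed $x,y$, the kernel of $T_i$ is at most $C|I_y|^{-1}\mathbf 1\{w-z\in12RI_y\}$. This is a convolution kernel in the $Y$ variables. By \eqref{e:W}, its $L^1(Y)$ norm is at most
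\[
CR^{2n}\frac{|I_y\cap Y|}{|I_y|}\le\frac{CR^{2n}}{|\pi I_y|}\le\frac{C(R\ell_i)^{2n}}{|W_y|}.
\]
Young's inequality in $Y$, Minkowski's inequality and Lemma~\ref{l:real} give $\|T_i\|\lesssim\ell_i^{6n}\tau_i^c$. This is $\lesssim1/R$ if $K_1$ is large.

The last assertion of the lemma follows by summing over dyadic $R$ and taking adjoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nehari}]
Every element of $H^1$ is a sum of polynomials whose norms add up to at most twice its norm. So we may assume that $F$ is a non-zero polynomial.

For $m\in\mathbb Z$, apply Lemma~\ref{l:shadow}(2) and (3) to $Z_m=\{z\in\Omega:2^m<|F(z)|\le2^{m+1}\}$. We get points $z_\alpha\in Z_m$, $\alpha=(m,i)$, whose shadows $Q_\alpha$ are disjoint for fixed $m$. We also get a partition of $Z_m$ into Borel sets $E_\alpha$ on which $[w]_{z_\alpha}\lesssim1$.

By the sub-mean value property, $2^{m/2}\lesssim\av{(F^*)^{1/2}}_{Q_\alpha}$. The part of $Q_\alpha$ where $F^*\le c2^m$ can be discarded from this average. Therefore, by Lemma~\ref{l:hardy}(1),
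\begin{equation}\label{e:pack}
\sum_\alpha2^m\sigma(Q_\alpha)\lesssim\sum_m2^{m/2}\int_{F^*>c2^m}(F^*)^{1/2}d\sigma\lesssim\|F\|_1 .
\end{equation}

Take the kernel $K$ of Lemma~\ref{l:kernel} with $N$ large, and put
\[
G_\alpha(u)=\int_{E_\alpha}K(u,w)JF(w)\,dw,\qquad F_\alpha=J^{-1}G_\alpha,\qquad k_\alpha=k_{z_\alpha}.
\]
By Lemma~\ref{l:tent}, $\sum G_\alpha=JF$ in $L^2(\Omega)$. So $\sum F_\alpha=F$ in $H^2$.

Fix $\alpha$ and write $[u]=[u]_{z_\alpha}$. For $w\in E_\alpha$ we have $[u]\lesssim[u]_w$ and $\delta(u)\le[u]_w\delta(w)$. With $L$ as in \eqref{e:peak}, Lemma~\ref{l:tent} gives
\[
X_\alpha:=\int_\Omega|G_\alpha|^2[u]^{2L+2}\delta\lesssim\int_{E_\alpha}|JF|^2\delta .
\]
We claim that $F_\alpha/k_\alpha\in H^2$ and $\|F_\alpha/k_\alpha\|_2^2\lesssim X_\alpha$. By \eqref{e:peak},
\[
|J(F_\alpha/k_\alpha)|\lesssim[u]^L\big(|G_\alpha|+|F_\alpha|/\delta(z_\alpha)\big).
\]
By \eqref{e:ray}, $[r\zeta]\lesssim[s\zeta]$ for $s\le r$. Hence
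\[
r|F_\alpha(r\zeta)|[r\zeta]^L\lesssim\int_0^r|G_\alpha(s\zeta)|[s\zeta]^Lds .
\]
On each ray, apply Hardy's inequality $\int_0^1(\int_0^r\Phi)^2(1-r)\,dr\le\int_0^1\Phi^2(1-r)^3dr$. Near the origin, where the Jacobian degenerates, $[u]\approx[0]$ and the sub-mean value property bounds $G_\alpha$ and $F_\alpha$ pointwise. Since $\delta(u)\le[u]\delta(z_\alpha)$, we obtain
\[
\int_\Omega|F_\alpha|^2[u]^{2L}\delta\lesssim\int_\Omega|G_\alpha|^2[u]^{2L}\delta^3\le\delta(z_\alpha)^2X_\alpha .
\]
The claim now follows from Lemma~\ref{l:hardy}(3) with $v=1$.

We have $F=\sum k_\alpha\cdot(F_\alpha/k_\alpha)$ and $\|k_\alpha\|_2^2\lesssim\sigma(Q_\alpha)$. By the Cauchy--Schwarz inequality, \eqref{e:pack} and Lemma~\ref{l:hardy}(1) with $p=1$,
\[
\sum_\alpha\|k_\alpha\|_2\|F_\alpha/k_\alpha\|_2\lesssim\Big(\sum_\alpha2^m\sigma(Q_\alpha)\Big)^{1/2}\Big(\int_\Omega\frac{|JF|^2}{|F|}\,\delta\Big)^{1/2}\lesssim\|F\|_1 .
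\]
This is the weak factorization.

Finally, let $\Gamma$ be as in the theorem. Taking $g=1$ shows that $\Gamma$ extends continuously to $H^2$. Each $k_\alpha$ is a uniform limit of polynomials, so $|\Gamma(F_\alpha)|\le\|k_\alpha\|_2\|F_\alpha/k_\alpha\|_2$. Summing gives $|\Gamma(F)|\lesssim\|F\|_1$, and the Hahn--Banach theorem provides $\phi$.
\end{proof}

\end{document}
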